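\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks,colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\dv}{div}

\title{A shadow proof of the Double Bubble Conjecture in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the standard double bubble uniquely minimizes area in $\R^n$, $n\ge2$, by applying the divergence theorem to two vector fields built from the shadows of the regions. Neither the regularity nor the stability of a minimizer is used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Double Bubble Conjecture}

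We give a short proof of the double bubble theorem, valid at once for all dimensions and all volumes.

\begin{theorem}[Double Bubble Conjecture]\label{t:main}
Let $n\ge2$ and $v_1,v_2>0$. Among all ways to enclose and separate the volumes $v_1$ and $v_2$ in $\R^n$, the standard double bubble, formed by three spherical caps (one possibly flat) that meet at $120$ degrees, has the least area. It is the only minimizer, up to congruence and null sets.
\end{theorem}

The planar case was settled in 1990 by Foisy, Alfaro, Brock, Hodges and Zimba~\cite{FABHZ}, and the case of equal volumes in $\R^3$ in 1995 by Hass, Hutchings and Schlafly (see~\cite{HS}). Hutchings~\cite{H} showed that a nonstandard minimizer would be a finite tree of bands around an axis. In 2000, Hutchings, Morgan, Ritor\'e and Ros~\cite{HMRR} ruled these out in $\R^3$ by an instability argument. Reichardt, Heilmann, Lai and Spielman~\cite{RHLS} carried that argument to $\R^4$. In 2007 Reichardt~\cite{R} carried it to $\R^n$, by classifying the ways in which Delaunay hypersurfaces can bound a band.

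In 2012, Lawlor~\cite{L} found a simpler proof. He lets the volumes and the weights of the three interfaces vary, and takes the competitor that does best relative to the standard bubble. He shows that it is generated by a finite network of smooth curves, and reaches a contradiction using its Gauss map and the isoperimetric inequality on the sphere.

In 2022, Milman and Neeman~\cite{MN} obtained the theorem from a structure theory for stable clusters, which rests on the regularity of their singular sets. In 2026, Wang built on that theory to treat up to $n$ bubbles~\cite{W1}, and then treated $n+1$ bubbles using optimal transport and a differential inequality on M\"obius orbits~\cite{W2}. These later proofs all give more than Theorem~\ref{t:main}.

Here we aim only at Theorem~\ref{t:main}, and need much less. About minimizers we quote only that they exist and are bounded. We never need to know that their interfaces are smooth, have constant mean curvature or meet at $120$ degrees, or that their regions have finitely many components. After a reduction to sets of revolution, the proof consists of the divergence theorem and one-variable calculus.

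\subsection{The Shadow Argument}

Let $E$ be any double bubble of revolution. Project its two regions along the axis, and choose the standard double bubble $B$ whose two shadows have the same measures. We will show that
\begin{equation}\label{e:idea}
\text{area}-\text{pressure}\cdot\text{volume}\quad\text{is at least as large for $E$ as for $B$,}
\end{equation}
where the pressures are those of $B$ in both cases. Minimizing over the pressures then gives the theorem.

To prove \eqref{e:idea}, move each shadow of $E$ radially onto the corresponding shadow of $B$. These two maps, viewed as vector fields, account for the volume term. What is left of the area is a cost paid by each line parallel to the axis as it crosses the interfaces. A line that meets both regions may pay less than it would for the two separately. So everything reduces to showing that $B$ saves the most, an inequality between two integrals in one variable (Proposition~\ref{t:overlap}).

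Several of the ideas are borrowed. For a single region, \eqref{e:idea} is an inequality of Bonnesen's type~\cite{B}. Its proof is close to Schmidt's proof of the isoperimetric inequality~\cite{S} and to Gromov's proof by the Knothe map~\cite[Appendix~I]{MS}. Using one field for each region is the paired calibration method of Lawlor and Morgan~\cite{LM}. Adapting a calibration to the competitor is the idea behind the planar proof of Dorff, Lawlor, Sampson and Wilson~\cite{DLSW}. The symmetry argument is Lawlor's~\cite[Prop.~6.6]{L}, and its bisection step goes back to White, Foisy and Hutchings~\cite{H}. To our knowledge, inequality \eqref{e:idea} for two regions and the estimate of the savings are new.

\section{Double bubbles}

\subsection{Notation and quoted facts}

Put $m=n-1$, and write points of $\R^n$ as $(x,z)\in\R\times\R^m$. The \emph{axis} is $\{z=0\}$, and the \emph{line over $z$} is $\R\times\{z\}$. We divide all areas and volumes by the volume of the unit ball of $\R^m$, so that a ball of radius $r$ in $\R^m$ has measure $r^m$.

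A \emph{double bubble} is a pair $E=(E_1,E_2)$ of disjoint sets of finite perimeter, taken up to null sets, with positive finite volumes $V(E)=(\abs{E_1},\abs{E_2})$. Let $E_0$ be the exterior. The interfaces are $\Sigma_{ij}=\partial^*E_i\cap\partial^*E_j$, and the area $P(E)$ is the sum of the areas of $\Sigma_{01}$, $\Sigma_{02}$ and $\Sigma_{12}$. Any hypersurface that encloses and separates $E_1$ and $E_2$ has area at least $P(E)$. On $\Sigma_{ij}$, let $\nu=(\nu_x,\nu_z)$ be the unit normal pointing from $E_i$ to $E_j$. We say that $E$ is \emph{of revolution} if both regions are invariant under $O(m)$ acting on $z$.

Besides the divergence theorem for sets of finite perimeter, we quote three standard facts.
\begin{enumerate}
\item[(A)] For any two volumes there is a double bubble of least area, and every such minimizer is bounded (Almgren; see \cite[Theorem~29.1]{M}).
\item[(B)] Two standard double bubbles with the same volumes are congruent (\cite[Prop.~2.1]{HMRR}, \cite[Prop.~6.2]{L}).
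\item[(C)] For almost every $z$, the line over $z$ is divided into finitely many intervals belonging to $E_0$, $E_1$ and $E_2$, and it passes between $E_i$ and $E_j$ exactly at its points of $\Sigma_{ij}$. For bounded Borel $g$,
\[
\int_{\Sigma_{ij}}g\,\abs{\nu_x}=\int_{\R^m}\ \sum_{x:\,(x,z)\in\Sigma_{ij}}g(x,z)\,dz
\]
(slicing and the coarea formula \cite[\S\S2.12,~3.11]{AFP}).
\end{enumerate}

\subsection{The standard double bubble}\label{s:standard}

Let $R>0$ and $\abs\theta<\pi/3$. Take three caps bounded by $\{x=0,\ \abs z=R\}$, making angles $2\pi/3+\theta$, $\theta$ and $\theta-2\pi/3$ with the flat disk. They form a standard double bubble. Its outer caps have curvatures
\[
\kappa_1=\frac{\sin(\pi/3-\theta)}R,\qquad \kappa_2=\frac{\sin(\pi/3+\theta)}R,
\]
and its middle cap has curvature $\kappa_2-\kappa_1$. The pair $\kappa=(\kappa_1,\kappa_2)$ is a smooth parameter ranging over $(0,\infty)^2$, and we call this bubble $B_\kappa$. Note that
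\begin{equation}\label{e:Q}
Q(\kappa_1R,\kappa_2R)=\tfrac34,\qquad\text{where } Q(u,v)=u^2-uv+v^2 .
\end{equation}

Suppose that $\kappa_1\le\kappa_2$. The two regions project onto balls in $\R^m$ of radii
\begin{equation}\label{e:rho}
\rho_1=1/\kappa_1,\qquad
\rho_2=\begin{cases}1/\kappa_2&\text{if }\kappa_2\le2\kappa_1,\\ R&\text{if }\kappa_2\ge2\kappa_1.\end{cases}
\end{equation}
In particular $\kappa_i\rho_i\le1$. The line over $z$ crosses each cap once if $\abs z<R$. If $\abs z>R$, it misses the middle cap, and it crosses the $i$th outer cap twice as long as $\abs z<\rho_i$. As $\theta$ runs from $0$ to $\pi/3$, the ratio $\rho_2/\rho_1$ runs continuously from $1$ to $0$. So every pair $\rho_1\ge\rho_2>0$ occurs.

Define
\[
G(\kappa)=P(B_\kappa)-m\,\kappa\cdot V(B_\kappa).
\]

\begin{lemma}\label{t:legendre}
For $v\in(0,\infty)^2$, the function $\kappa\mapsto G(\kappa)+m\,\kappa\cdot v$ attains its minimum on $(0,\infty)^2$. At every minimum point, $V(B_\kappa)=v$, and so the minimum value is $P(B_\kappa)$.
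\end{lemma}

\begin{proof}
The caps of $B_\kappa$ have mean curvatures $m\kappa_1$, $m\kappa_2$ and $m(\kappa_2-\kappa_1)$, and their conormals sum to zero along the junction. Hence $dP=m\,\kappa\cdot dV$ along the family $B_\kappa$. Applied to dilations, this gives $P=n\,\kappa\cdot V$, so $G=P/n$. Since $B_\kappa$ contains a hemisphere of radius $1/\min\kappa_i$, our function tends to infinity when either $\kappa_i$ tends to $0$ or $\infty$. It therefore has a minimum. Its differential is $m\,(v-V(B_\kappa))\cdot d\kappa$, which must vanish there.
\end{proof}

\section{Symmetry of minimal double bubbles}

\begin{lemma}\label{t:symmetry}
If every minimizer of revolution is standard, then every minimizer is standard.
\end{lemma}

\begin{proof}
Let $E$ be a minimizer whose regions are symmetric in $j$ mutually orthogonal hyperplanes. We show that $E$ is standard by downward induction on $j$.

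Let $j=m$, and take the hyperplanes to be $\{z_k=0\}$. If $m=1$, then $E$ is already of revolution. Otherwise let $\phi$ be the polar angle in a coordinate plane $(z_k,z_l)$. Since $E$ is invariant under $\phi\mapsto\phi+\pi$, it is the preimage of a double bubble $E'$ under the two-to-one map $\phi\mapsto2\phi$. This map has Jacobian $2$, and it branches along a set of zero area. So
\[
V(E')=V(E),\qquad P(E')=\int_{\Sigma_{01}\cup\Sigma_{02}\cup\Sigma_{12}}\sqrt{1-\tfrac34\nu_\phi^2},
\]
where $\nu_\phi$ is the angular component of $\nu$. By minimality $\nu_\phi=0$ almost everywhere, which says that $E$ is invariant under all rotations of this plane. Such rotations and the given reflections generate $O(m)$. So $E$ is of revolution, and hence standard.

Let $j<m$. Project the two volumes onto a $2$-plane parallel to all $j$ hyperplanes. The planar ham sandwich theorem gives a hyperplane $H$, orthogonal to the others, that bisects both volumes. Reflect each half of $E$ in $H$ to form double bubbles $E^+$ and $E^-$. Their volumes are those of $E$, and the average of their areas is $P(E)$ minus the area of the interfaces lying in $H$. So both are minimizers, and no area lies in $H$; that is, the two halves have the same trace on $H$. By induction $E^\pm$ are standard, and by symmetry their axes lie in $H$. By (B) they are congruent, and they have the same section by $H$. Thus $E^+=E^-=E$.
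\end{proof}

\section{Calibration by shadows}\label{s:calibration}

In Sections~\ref{s:calibration}--\ref{s:shadow}, $E$ is any bounded double bubble of revolution. It need not be a minimizer.

\subsection{The fields $X_i$}

For $i=1,2$, let $f_i(z)$ be the length of the part of $E_i$ on the line over $z$. The \emph{shadow} of $E_i$ is the radially symmetric set $D_i=\{f_i>0\}\subset\R^m$. Write $\abs{D_i}=\rho_i^m$, and label the regions so that $\rho_1\ge\rho_2$. Fix $\kappa$, and with it $R$, so that \eqref{e:rho} holds.

Define $r_i(y)\in[0,y]$ by $r_i(y)^m=\abs{D_i\cap\{\abs z<y\}}$, and put
\[
u_i(z)=\kappa_i\,r_i(\abs z)\in[0,1],\qquad X_i(z)=u_i(z)\,\frac z{\abs z},\qquad u_0=0,\quad X_0=0.
\]
The map $X_i/\kappa_i$ carries $D_i$ onto the ball of radius $\rho_i$ and preserves measure. We also regard $X_i$ as a vector field on $\R^n$, orthogonal to the axis. Since $r_i$ is absolutely continuous, $X_i$ is continuous and locally in $W^{1,1}$. By mollification, the divergence theorem applies to it. At almost every point of $D_i$, with $y=\abs z$, we have $r_i'=(y/r_i)^{m-1}$. The arithmetic--geometric mean inequality then gives
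\begin{equation}\label{e:div}
\dv X_i=\kappa_i\Bigl(r_i'+(m-1)\frac{r_i}y\Bigr)\ge m\kappa_i .
\end{equation}

Let
\[
w(u)=\sqrt{1-u^2},\qquad w_{ij}=w(u_i-u_j).
\]
Then $(w_{ij},X_i-X_j)$ is a unit vector, so on $\Sigma_{ij}$,
\begin{equation}\label{e:cs}
1\ge(X_i-X_j)\cdot\nu_z+w_{ij}\abs{\nu_x}.
\end{equation}
Integrate \eqref{e:cs} over the three interfaces. The first terms add up to the flux of $X_1$ out of $E_1$ plus the flux of $X_2$ out of $E_2$. By \eqref{e:div} and (C),
\begin{equation}\label{e:cost}
P(E)\ge m\,\kappa\cdot V(E)+\int_{\R^m}\operatorname{cost}(z)\,dz,
\end{equation}
where the line over $z$ pays $w_{ij}(z)$ each time it crosses $\Sigma_{ij}$.

\subsection{The cost of a line}

Almost every line visits the sets $E_0,E_1,E_2$ in a finite closed walk that starts at $E_0$. If it meets $E_i$ but not the other region, it pays at least $2w(u_i)$. If it meets both regions, then either it crosses all three interfaces, or it crosses two of them at least twice each. In that case it pays at least $2w(u_1)+2w(u_2)-S$, where the \emph{saving} $S$ is
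\begin{gather*}
S=\max\{0,\ \sigma(u_1,u_2),\ \tau(u_1,u_2),\ \tau(u_2,u_1)\},\\
\sigma(u,v)=w(u)+w(v)-w(u-v),\qquad \tau(u,v)=2w(v)-2w(u-v).
\end{gather*}
The four entries come from the walks $01020$, $0120$, $01210$ and $02120$. Because $X_i/\kappa_i$ preserves measure, \eqref{e:cost} yields
\[
P(E)-m\,\kappa\cdot V(E)\ge\sum_{i=1}^2\int_{\abs z<\rho_i}2w(\kappa_i\abs z)\,dz-\int_{D_1\cap D_2}S\,dz .
\]

Now make the same computation for $B_\kappa$. There $X_i=\kappa_iz$ on the $i$th shadow, and \eqref{e:div} and \eqref{e:cs} are equalities. By Section~\ref{s:standard}, a line saves exactly $\sigma(\kappa_1\abs z,\kappa_2\abs z)$ if $\abs z<R$, and nothing otherwise. Subtracting, we obtain
\begin{equation}\label{e:deficit}
P(E)-m\,\kappa\cdot V(E)-G(\kappa)\ \ge\ \int_{\abs z<R}\sigma(\kappa_1\abs z,\kappa_2\abs z)\,dz-\int_{D_1\cap D_2}S\,dz .
\end{equation}

\section{Savings lemmas}

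We want the right side of \eqref{e:deficit} to be nonnegative. This would be easy if $S$ were always $\sigma^+=\max\{\sigma,0\}$, because $\sigma$ is monotone. The only obstacle is that a line may do better by passing through one region on both sides of the other.

\begin{definition}
An ordered pair $(u,v)\in[0,1]^2$ is \emph{wet} if $\tau(u,v)>\sigma(u,v)$, that is, if $w(v)>w(u)+w(u-v)$.
\end{definition}

\begin{lemma}\label{t:basic}
The following hold on $[0,1]^2$.
\begin{enumerate}
\item $\sigma$ is symmetric and nonincreasing in each variable, strictly so when the other variable is positive. If $u\ge v$, then $\sigma(u,v)$ does not increase when $u$ is raised with the product $uv$ held fixed.
\item $\tau(u,v)>0$ exactly when $2v<u$. Where $2v\le u$, the function $\tau$ is increasing in $u$, and decreasing and convex in $v$.
\item The numbers $w(u)$, $w(v)$, $w(u-v)$ satisfy the triangle inequalities exactly when $Q(u,v)\le\frac34$, and strictly exactly when $Q(u,v)<\frac34$. The pair $(u,v)$ is wet exactly when $2v<u$ and $Q(u,v)>\frac34$. In that case $u>\frac{\sqrt3}2$ and $v<\frac12$.
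\end{enumerate}
\end{lemma}

\begin{proof}
The derivative $w'(u)=-u/w(u)$ is strictly decreasing, so $\sigma_u=w'(u)-w'(u-v)<0$ for $v>0$. For $u\ge v$, the number $w(u)$ is the smallest of the three, so
\[
u\sigma_u-v\sigma_v=-\frac{u^2}{w(u)}+\frac{v^2}{w(v)}+\frac{u^2-v^2}{w(u-v)}\le0 .
\]
This proves (1). Part (2) holds because $w$ is even and both $w$ and $w''=-w^{-3}$ decrease on $[0,1)$. For (3), call the three numbers $w_1,w_2,w_3$. Expanding Heron's product gives
\[
(w_1+w_2+w_3)\prod_k(w_1+w_2+w_3-2w_k)=3-4Q(u,v),
\]
and at most one factor can be negative. If $2v<u$, then $w(v)$ is the largest of the three numbers, and $Q(u,v)\le u^2$.
\end{proof}

The next lemma shows that a wet pair saves less than twice as much as a suitable dry one, and that it must be very lopsided. Put $\gamma=7-4\sqrt3=0.0717\ldots$

\begin{lemma}\label{t:wet}
Let $0<2q\le p\le1$ and $Q(p,q)=\frac34$. Suppose that $(pb,qa)$ is wet, where $a>0$ and $b\le1$. Then
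\[
\tau(pb,qa)<2\,\sigma\bigl(p\sqrt{ab},\,q\sqrt{ab}\,\bigr)\qquad\text{and}\qquad b\ge a^\gamma .
\]
\end{lemma}

\begin{proof}
Put $u=pb$. We have $Q(u,qb)\le\frac34$, and $Q(u,\cdot)$ decreases on $[0,u/2]$. So Lemma~\ref{t:basic}(3) shows that $\lambda=a/b<1$ and that $\tau(u,qb)\le2w(u)$. Also $\tau(u,0)\le2$. By the convexity of $\tau(u,\cdot)$ and the strict concavity of the square root,
\[
\tfrac12\tau(u,qa)\le(1-\lambda)+\lambda w(u)<\sqrt{1-\lambda u^2}=w\bigl(p\sqrt{ab}\,\bigr).
\]
The last quantity is at most $\sigma(p\sqrt{ab},q\sqrt{ab})$, because $q\le p-q$.

For the second claim we may assume $b<1$. We have
\begin{align*}
0>Q(p,q)-Q(pb,qa)&=p^2(1-b^2)+q^2(1-a^2)-pq(1-ab)\\
&\ge pq\Bigl(2\sqrt{(1-a^2)(1-b^2)}-(1-ab)\Bigr).
\end{align*}
Write $a=e^{-\alpha}$ and $b=e^{-\beta}$, with $0<\beta<\alpha$. By the Cauchy--Schwarz inequality and the last display,
\[
\Bigl(\frac{1-ab}{\alpha+\beta}\Bigr)^2=\Bigl(\int_0^1a^sb^s\,ds\Bigr)^2\le\frac{(1-a^2)(1-b^2)}{4\alpha\beta}<\frac{(1-ab)^2}{16\alpha\beta}.
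\]
Thus $(\alpha+\beta)^2>16\alpha\beta$, which means that $\beta<\gamma\alpha$.
\end{proof}

\section{The overlap estimate}

\begin{proposition}\label{t:overlap}
We have
\[
\int_{D_1\cap D_2}S\,dz\le\int_{\abs z<R}\sigma(\kappa_1\abs z,\kappa_2\abs z)\,dz .
\]
If equality holds, then $\abs{D_1\cap D_2}\ge R^m$, and the shadows coincide inside the smallest ball about $0$ in which $D_1\cap D_2$ has measure $R^m$.
\end{proposition}

\begin{proof}
Scale so that $\rho_2=1$, and let $T=\abs{D_1\cap D_2}\le1$. For a ``time'' $t\in(0,T]$, take the smallest ball about $0$ in which $D_1\cap D_2$ has measure $t$. Let $t_i=t_i(t)$ be the measure of $D_i$ in this ball. Then $t_i-t$ is nonnegative and nondecreasing, $t_2\le1$, and $u_i=\kappa_it_i^{1/m}$ on the boundary of the ball. Regard $u_i$ and $S$ as functions of $t$, and put $S=0$ on $(T,1]$. The standard bubble's saving at time $t\in[0,1]$ is
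\[
s(t)=\sigma^+(\kappa_1t^{1/m},\kappa_2t^{1/m}).
\]
By Lemma~\ref{t:basic} and \eqref{e:Q}, $s$ is nonincreasing, and positive for $t<R^m$. If $R<1$, then $\kappa_2<2\kappa_1$, so the largest of the three numbers in Lemma~\ref{t:basic}(3) is $w(u-v)$, and $\sigma(\kappa_1R,\kappa_2R)=0$. So $s=0$ for $t>R^m$, and our task is to prove
\[
\int_0^1S\,dt\le\int_0^1s\,dt .
\]

At a time when neither $(u_1,u_2)$ nor $(u_2,u_1)$ is wet, Lemma~\ref{t:basic}(1) gives
\begin{equation}\label{e:dry}
S=\sigma^+(u_1,u_2)\le s(t),
\end{equation}
with equality for $t<R^m$ only if $t_1=t_2=t$. There are two cases.

\smallskip\noindent$\bullet$ \emph{Case 1: $(u_1,u_2)$ is never wet.} Call a time wet if $(u_2,u_1)$ is wet, and dry otherwise. We will compare $S$ with $s$ along a clock that runs at double speed at wet times.

Put $a=t^{1/m}$ and $b=t_2^{1/m}\ge a$, so that $u_1\ge\kappa_1a$ and $u_2=\kappa_2b$. At a dry time, both parts of Lemma~\ref{t:basic}(1) give
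\begin{equation}\label{e:one}
S\le\sigma^+(\kappa_2b,\kappa_1a)\le\sigma^+\bigl(\kappa_2\sqrt{ab},\,\kappa_1\sqrt{ab}\,\bigr)=s\bigl(\sqrt{t\,t_2}\,\bigr).
\end{equation}
At a wet time, $(\kappa_2b,\kappa_1a)$ is also wet, and $S=\tau(u_2,u_1)\le\tau(\kappa_2b,\kappa_1a)$. Let $p=\kappa_2$ and $q=\min\{\kappa_1,\kappa_2/2\}$. By \eqref{e:Q} and \eqref{e:rho}, $Q(p,q)=\frac34$: either $R=1$ and $q=\kappa_1$, or $(p,q)=(1,\frac12)$. Apply Lemma~\ref{t:wet} with $a'=\kappa_1a/q\ge a$ in place of $a$. The pair $\sqrt{a'b}\,(p,q)$ has the same product as $\sqrt{ab}\,(\kappa_2,\kappa_1)$, and $p/q\ge\kappa_2/\kappa_1\ge1$. So Lemma~\ref{t:basic}(1) turns the conclusions into
\begin{equation}\label{e:two}
S<2\,s\bigl(\sqrt{t\,t_2}\,\bigr)\qquad\text{and}\qquad t_2\ge t^\gamma .
\end{equation}

Next we show that wet times are scarce. The function $t^\gamma-t$ is concave and vanishes at $0$ and $1$. At $t=\frac1{16}$ it exceeds $\frac34$, since $16^{-\gamma}>e^{-1/5}>\frac{13}{16}$. Hence at every wet time
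\[
t_2-t\ge\min\{12\,t,\ \tfrac45(1-t)\}.
\]
Fix $t\le T$ and put $L=t_2(t)-t$, so that $t\le1-L$. Since $t_2-t$ is nondecreasing, all wet times up to $t$ lie in $[0,\frac1{12}L]\cup[1-\frac54L,\,1-L]$. Their measure $W=W(t)$ is therefore at most $L/3$. It is also at most $t$, so
\[
(t+W)^2\le t^2+3tW\le t^2+tL=t\,t_2 .
\]
Thus the clock $h(t)=t+W(t)$ satisfies $h\le\sqrt{t\,t_2}\le1$. Almost everywhere, $h'=1$ at dry times and $h'=2$ at wet times. Since $s$ is nonincreasing, \eqref{e:one} and \eqref{e:two} give
\[
\int_0^TS\,dt\le\int_0^Ts(h)\,h'\,dt\le\int_0^1s\,dt .
\]
If equality holds, then almost every time is dry, by \eqref{e:two}. Then \eqref{e:dry} forces $T\ge R^m$, and $t_1=t_2=t$ for $t<R^m$. This is the stated condition.

\smallskip\noindent$\bullet$ \emph{Case 2: $(u_1,u_2)$ is wet at some time.} At that time $u_1>\frac{\sqrt3}2$ and $u_2<\frac12$. Both functions are nondecreasing, so $(u_2,u_1)$ is never wet. Let $t_0$ be the infimum of the times at which $u_1>\frac{\sqrt3}2$. Use the variable $v=\kappa_2t^{1/m}$, which satisfies $v\le u_2$ for $t\le T$. Its value $v_0$ at $t_0$ is less than $\frac12$, and its value at $t=1$ is $\kappa_2\ge\frac{\sqrt3}2$.

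Outside the interval $v_0\le v\le\frac35$ no pair is wet, so $S\le s$ there. Inside it, Lemma~\ref{t:basic} gives
\[
S\le\max\bigl\{0,\ \sigma(\tfrac{\sqrt3}2,v),\ \tau(1,v)\bigr\}\qquad\text{and}\qquad s\ge\sigma(v,v)=2w(v)-1 .
\]
Therefore $s-S\ge\mu(v)-1$, where
\[
\mu(v)=\min\bigl\{2w(v),\ \ w(v)+w(\tfrac{\sqrt3}2-v)-\tfrac12,\ \ 2w(1-v)\bigr\}.
\]
The function $\mu$ is concave, with $\mu(0)=0$, $\mu(\frac15)=\frac65$ and $\mu(\frac35)>\frac65$. (At the last two points the middle entry is $1.22\ldots$ and $1.26\ldots$) So on $[0,\frac35]$ we have
\[
\mu(v)-1\ge\psi(v):=\min\{6v-1,\tfrac15\},
\]
strictly near $\frac35$. The function $\psi$ is nondecreasing, changes sign at $\frac16$, and has integral zero over $[0,\frac35]$. Consequently
\[
\int_{v_0}^{3/5}(s-S)\,v^{m-1}dv>\int_{v_0}^{3/5}\psi\,v^{m-1}dv\ge6^{1-m}\int_{v_0}^{3/5}\psi\,dv\ge0 .
\]
Since $dt$ is a constant multiple of $v^{m-1}dv$, the inequality holds strictly in this case.
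\end{proof}

\section{The shadow inequality}\label{s:shadow}

We can now state \eqref{e:idea} precisely and settle the case of equality.

\begin{proposition}\label{t:shadow}
Let $E$ be a bounded double bubble of revolution, and let $B_\kappa$ have shadows of the same measures. Then
\[
P(E)\ge G(\kappa)+m\,\kappa\cdot V(E).
\]
If equality holds and $V(E)=V(B_\kappa)$, then $E$ is congruent to $B_\kappa$.
\end{proposition}

\begin{proof}
The inequality is \eqref{e:deficit} combined with Proposition~\ref{t:overlap}. Suppose that equality holds. Then equality holds in Proposition~\ref{t:overlap}, almost every line follows a cheapest walk, and by \eqref{e:cs},
\begin{equation}\label{e:normal}
\nu_z=X_i-X_j,\qquad\abs{\nu_x}=w_{ij}\qquad\text{almost everywhere on }\Sigma_{ij}.
\end{equation}
We will integrate \eqref{e:normal} using the following consequence of the divergence theorem. For smooth $\varphi$, the distributional gradient of $z\mapsto\int\varphi(x)\mathbf 1_{E_i}(x,z)\,dx$ is the projection to $\R^m$ of the measure $-\varphi\,\nu_z$ on $\partial^*E_i$.

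\smallskip\noindent$\bullet$ \emph{The shadows are balls.} Let $y_0$ be the radius of the ball in Proposition~\ref{t:overlap}. Inside it $\abs{u_1-u_2}\le(\kappa_2-\kappa_1)R<1$, and outside it both $u_i$ are positive. So $w_{12}>0$ everywhere. The overlap can extend beyond this ball only if $R<\rho_2$. There $u_i>\kappa_iR>\frac12$, so no pair is wet and $\sigma(u_1,u_2)<0$. A cheapest walk then avoids $\Sigma_{12}$. By (C) and \eqref{e:normal}, $\Sigma_{12}$ has no area over $\{\abs z>y_0\}$.

On $\Sigma_{10}$ and $\Sigma_{20}$, the vector $\nu_z=X_i$ points away from the axis. Taking $\varphi=1$, we see that $f_1+f_2$ is nonincreasing in $\abs z$, and that each $f_i$ is nonincreasing for $\abs z>y_0$. The first fact makes $D_1\cup D_2$ a ball, so both shadows contain $\{\abs z<y_0\}$. The second then makes each $D_i$ a ball. Hence $X_i=\kappa_iz$ for $\abs z<\rho_i$, and $y_0=R$.

\smallskip\noindent$\bullet$ \emph{The interfaces are the standard caps.} For $\abs z<R$ the three costs $w_{ij}$ satisfy strict triangle inequalities, so a cheapest walk crosses each interface once. For $R<\abs z<\rho_i$ it crosses $\Sigma_{0i}$ twice and avoids $\Sigma_{12}$. So for almost every $\abs z<\rho_i$, the line over $z$ meets $E_i$ in a single interval $(e^-,e^+)$. Its ends lie on the same interfaces as they do for $B_\kappa$, possibly in the opposite order.

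Over $\{\abs z<\rho_i\}$ we have $\nu_x\ne0$ almost everywhere on $\partial^*E_i$. Take $\varphi=1$ and $\varphi=2x$, and use (C). We find that $f_i=e^+-e^-$ and $(e^+)^2-(e^-)^2$ are in $W^{1,1}$ on this ball, with gradients
\[
-(N^++N^-)\qquad\text{and}\qquad-2(e^+N^++e^-N^-),
\]
where $N^\pm$ is the value of $\nu_z/\abs{\nu_x}$ at the end $e^\pm$. By \eqref{e:normal}, $f_i$ has the same gradient as it does for $B_\kappa$. The volumes agree, so $f_i$ is the same function as for $B_\kappa$; in particular it is continuous and positive. It follows that $e^\pm$ are radial $W^{1,1}_{\mathrm{loc}}$ functions with $\nabla e^\pm=\mp N^\pm$.

Such functions are continuous for $z\ne0$. So the two adjacent intervals occur in the same order for all $0<\abs z<R$. After reflecting $x$ if necessary, this is their order in $B_\kappa$. Now every endpoint has the same gradient as in $B_\kappa$. Each $E_i$ is therefore a translate of the corresponding region of $B_\kappa$, and the two translations agree because the intervals are adjacent.
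\end{proof}

\section{Proof of the Double Bubble Conjecture}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By (A), minimizers with volumes $v=(v_1,v_2)$ exist and are bounded. By (B) and Lemma~\ref{t:symmetry}, it is enough to show that a minimizer $E$ of revolution is standard. Let $B_\kappa$ have shadows of the same measures as $E$, and let $\kappa^*$ be a minimum point in Lemma~\ref{t:legendre}. Then $B_{\kappa^*}$ has volumes $v$, and Proposition~\ref{t:shadow} gives
\[
P(E)\ge G(\kappa)+m\,\kappa\cdot v\ge G(\kappa^*)+m\,\kappa^*\cdot v=P(B_{\kappa^*})\ge P(E).
\]
So equality holds throughout. In particular $\kappa$ is also a minimum point, and $V(B_\kappa)=v$ by Lemma~\ref{t:legendre}. By Proposition~\ref{t:shadow}, $E$ is congruent to the standard double bubble $B_\kappa$.
\end{proof}

\end{document}
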